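\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\APS}{\mathrm{APS}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\title[The Atiyah-Patodi-Singer theorem on Lipschitz domains]
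{The Atiyah-Patodi-Singer index theorem for elliptic operators on Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an Atiyah-Patodi-Singer index formula for elliptic differential operators of any order on compact Lipschitz domains in a smooth $n$-manifold. The boundary operator is formed with a smooth transversal vector field. In general it is not self-adjoint and has discontinuous coefficients. For $n\leq 4$, its eta invariant exists and the formula holds on every Lipschitz domain, with a bounded boundary integrand in which no curvature of the boundary appears. For $n\geq 5$, the formula holds if the boundary is also of Sobolev class $H^{n/2-1}$. This exponent is sharp, already for the spin Dirac operator. The eta invariant also exists on manifolds with corners of every dimension. These results answer a question of Bandara, Goffeng and Saratchandran.
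\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorem of Atiyah-Patodi-Singer \cite{APS} expresses the index of a first order elliptic operator on a manifold with smooth boundary as an interior integral, corrected by the eta invariant of a self-adjoint operator $A$ on the boundary. Gilkey \cite{Gi93} and Grubb \cite{Gr92,Gr99} removed the assumption of a product structure, at the cost of a local boundary integral. Extending \cite{BB}, B\"ar-Bandara \cite{BBan} showed that the boundary condition makes sense for every first order elliptic operator and every transversal vector field, although $A$ is then only bisectorial.

At the end of \cite[Section 8]{BGS}, Bandara-Goffeng-Saratchandran ask for a formula for the index, for a general transversal vector field, in terms of local data and the spectrum of $A$. They also raise the index problem for operators of higher order. They point to Lipschitz boundaries as the reason why the first question matters: such a boundary has no continuous normal, but it does have smooth transversal vector fields.

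In this paper we solve the problem on Lipschitz domains, for operators of any order. The main difficulty is the existence of the eta invariant. In dimension $n$, the eta series converges for $\Re s>n-1$, and the usual continuation to $s=0$ differentiates the coefficients of $A$ at least $n-1$ times. On a Lipschitz boundary these coefficients are merely bounded. We show that {\bf up to dimension four no further regularity is needed}, and we find the sharp amount of regularity in every higher dimension.

\subsection{Main results and overview of paper}

Let $X$ be a smooth manifold of dimension $n=d+1\geq 2$ with a smooth positive density. Let $D$ be an elliptic differential operator of order $m>0$ between hermitian vector bundles $E,F\to X$. Let $M\subseteq X$ be a compact domain whose boundary $\Sigma$ is locally a Lipschitz graph. We fix a connection $\nabla$ on $E$ and a smooth vector field $T$ which is \emph{transversal} to $\Sigma$. This means that near each point of $\Sigma$ there are smooth coordinates $(x,t)$ in which
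$$T=\partial_t\quad\mbox{and}\quad M=\{t\geq f(x)\},\quad\mbox{with $f$ Lipschitz}.$$
Such vector fields always exist \cite{HMT}. We say that $\Sigma$ is of class $H^r$ if the functions $f$ are.

Suppose first that $m=1$. Let $\vartheta$ be the conormal of $\Sigma$ with $\vartheta(T)=1$, which is defined almost everywhere. Along $\Sigma$, the equation
\begin{equation}\label{eq:A}
D=\sigma_D(\vartheta)(\nabla_T+A)
\end{equation}
defines a tangential operator $A$ on $L^2(\Sigma;E)$ with domain $H^1(\Sigma;E)$. This is the well adapted boundary operator of \cite{BGS}. For general $m$, the eigenvalues of $A$ are replaced by the \emph{indicial roots}, which are the exponents $\lambda$ of the solutions $e^{-\lambda t}v(x)$ of $D$ with its coefficients frozen on $\Sigma$. We assume throughout that no indicial root is purely imaginary. As in \cite{BBan,BGS}, this can be arranged by a real shift, that is, by adding a constant to $\nabla_T$.

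\begin{thm}\label{thm:1}
The space $\cW$ of boundary values $\gamma u$ of sections $u\in H^m(M;E)$ carries a bounded projector $\chi^+$ associated with the indicial roots in the right half-plane. The domain
$$\dom(D_\APS):=\{u\in H^m(M;E):\chi^+\gamma u=0\}$$
defines a closed Fredholm realisation of $D$. If $m=1$, then $A$ is bisectorial, its eigenvalues are the indicial roots, $\chi^+=\chi^+(A)$ on $\cW=H^{1/2}(\Sigma;E)$, and $\dom(D_\APS^*)\subseteq H^1(M;F)$.
\end{thm}

The reader can find this theorem in Subsections \ref{subsec:proj} and \ref{subsec:fred}. Counting indicial roots with algebraic multiplicity, we set
$$\eta(s):=\sum_{\Re\lambda>0}\lambda^{-s}-\sum_{\Re\lambda<0}(-\lambda)^{-s},\qquad \Re s>d.$$
We say that \emph{the eta invariant exists} if $\eta(s)$ extends meromorphically to $\Re s>0$, with poles at most at $1,\ldots,d$, and has a limit $\eta:=\lim_{s\downarrow0}\eta(s)$. We write $\alpha_D$ for the Atiyah-Singer density, that is, the constant term as $\epsilon\downarrow 0$ of the difference of the pointwise traces of $e^{-\epsilon D^*D}$ and $e^{-\epsilon DD^*}$. It is locally determined by $D$, and for a twisted Dirac operator it is the usual form $\hat A\wedge\mathrm{ch}$. The following is our main result.

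\begin{thm}\label{thm:2}
Let $\Sigma$ be Lipschitz. If $n\geq5$, assume also that $\Sigma$ is of class $H^{n/2-1}$. Then the eta invariant exists and
\begin{equation}\label{eq:main}
\ind(D_\APS)=\int_M\alpha_D+\int_\Sigma\beta-\frac{\eta}{2}.
\end{equation}
If $n$ is odd, both integrands vanish and $\ind(D_\APS)=-\eta/2$. If $n$ is even, $\beta$ is an integrable density, given in charts by a finite sum of monomials
\begin{equation}\label{eq:monomial}
c(x,f(x))\,\partial^{\mu_1}f\cdots\partial^{\mu_J}f\,\mathrm dx
\end{equation}
with $J\geq0$, $\sum_l|\mu_l|\leq n-1$ and $1\leq|\mu_l|\leq\max(1,n/2-1)$. The coefficients $c(x,t)$ are smooth and independent of $f$. Given the coordinates and a partition of unity, they are computed from a finite jet at $(x,t)$ of $D$, $\nabla$, the metrics and the density.
\end{thm}

For $n=4$, the density $\beta$ is thus a polynomial of degree at most three in the slope $\mathrm df$. In particular, the edges and vertices of a polyhedral domain contribute no separate terms. In any dimension, the index for every other Fredholm boundary condition $B\subseteq\cW$ is obtained by adding the index of the Fredholm pair $(B,\chi^+\cW)$, see Proposition \ref{prop:B}. We remark that $\beta$, like $\alpha_D$ for a general operator, is produced by a finite symbol computation. We do not express it as a characteristic form.

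Theorem \ref{thm:2} is proven in Subsection \ref{subsec:proofs}. Neither the bound $n\leq4$ nor the exponent $n/2-1$ can be improved.

\begin{thm}\label{thm:3}
Let $n\geq5$ and $1\leq r'<n/2-1$. There is a compact domain with $C^{r'}$ boundary in a Riemannian spin $n$-manifold, and a transversal vector field, with the following property. The eta function of the spin Dirac operator, formed with the Levi-Civita connection, has no meromorphic extension to $\Re s>0$.
\end{thm}

This is proven in Section \ref{sec:sharp}. Below the threshold a renormalised formula survives. In Subsection \ref{subsec:cutoff} we define an explicit odd function $\tilde\phi$, which decays at infinity and is asymptotic to $\operatorname{sgn}\Re z$ at $z=0$.

\begin{thm}\label{thm:4}
For every Lipschitz domain of any dimension,
$$\ind(D_\APS)=\int_M\alpha_D+\lim_{R\to\infty}\Big(\int_\Sigma\beta_R-\frac12\sum_\lambda\tilde\phi(\lambda/R)\Big).$$
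Here $\beta_R$ is built from multilinear singular integrals of $f$ at scale $1/R$. Their kernels decay rapidly and are computed from jets of $D$ in an arbitrarily thin neighbourhood of $\Sigma$. If $M$ is a smooth submanifold with corners, of any codimension, then the eta invariant exists and the two terms converge separately, the sum converging to $\eta$.
\end{thm}

The densities $\beta_R$ are defined, and the theorem is proven, in Subsection \ref{subsec:proofs}.

Let us place these results in context. For smooth boundaries, \eqref{eq:main} is close to known index formulas on manifolds with cylindrical ends. These are due to Melrose \cite{Me93}, Piazza \cite{Pi} and Melrose-Nistor \cite{MN}, and in dimension two to Fedosov-Schulze-Tarkhanov \cite{FST} and Savin-Zhuikov \cite{SZ}. Our treatment of the smooth case uses the trace defect argument of \cite{Me93,MN}, and Melrose's view of the eta invariant as a regularised winding number \cite{Me95,LP}. We include a proof because we need to know how $\beta$ depends on $f$.

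Much less is known for rough boundaries. Ballmann-Br\"uning-Carron \cite{BBC} treat Dirac systems with Lipschitz coefficients on $C^{1,1}$ manifolds, with self-adjoint boundary operators. Hilsum \cite{Hi} constructs an eta invariant for the signature operator of a Lipschitz manifold by methods specific to that operator, see also \cite[Example 10.21]{DGM}. Corners of codimension two are studied for Dirac operators in \cite{Mu,HMM} by passing to complete metrics. To our knowledge, the conclusion of Theorem \ref{thm:2} for Lipschitz boundaries is new even for the spin Dirac operator on a four-manifold. The principle that trace asymptotics need only half of the expected derivatives, measured in $L^2$, appears for Schr\"odinger potentials in the work of Smith-Zworski \cite{SmZw}.

\subsection{Overview of contents}

In Section \ref{sec:bvp} we conjugate $\zeta+A$ by $e^{\zeta f}$. This removes $\mathrm df$ from the spectral problem, so that the indicial roots depend on $f$ only through Lipschitz coefficients. Section \ref{sec:smooth} introduces a cut-off spectral asymmetry and treats smooth boundaries.

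Section \ref{sec:rough} is the core of the paper. There the variation of the cut-off asymmetry is expanded in finite differences of $f$, with no derivatives taken. After integration over the boundary, the terms of degree at least three have the required asymptotics. The terms of lower degree would be too large, but a reflection symmetry, valid for every differential operator, makes them vanish or gain a degree. Section \ref{sec:sharp} contains the counterexample, and Appendix \ref{app} contains three lemmas from real analysis.

\subsection{Notation}

We write $a\lesssim b$ for an inequality up to a constant, and set $\langle y\rangle:=(1+|y|^2)^{1/2}$, $D_x:=-i\partial_x$ and $\delta_yg(z):=g(z+y)-g(z)$. The Schatten classes are denoted by $\mathcal S_p$, see \cite{Si}. The \emph{weight} of a monomial \eqref{eq:monomial} is $\sum_l|\mu_l|$. We often omit bundles from the notation for function spaces. Throughout,
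$$r:=\max(1,n/2-1).$$

\section{The Atiyah-Patodi-Singer realisation}\label{sec:bvp}

\subsection{Setup}

The short flow lines of $T$ through $\Sigma$ form a closed smooth $d$-manifold $Y$, with the coordinates $x$ as charts. Two local choices of $t$ differ by a smooth function on $Y$. A partition of unity therefore gives a global $t$, which can be made as small as we like on $\Sigma$. We obtain a neighbourhood $Y\times I$ of $\Sigma$, with $I\ni0$ an open interval, in which $M=\{t\geq f(x)\}$ for a Lipschitz function $f:Y\to I$. We identify $\Sigma$ with $Y$.

We trivialise $E$ along $T$ by parallel transport, and identify $F$ with $E$ using the coefficient of $\partial_t^m$. Then
$$D=\sum_{j=0}^mA_j(t)\partial_t^j,\qquad A_m=1,$$
where $A_j(t)$ has order at most $m-j$ on $Y$. For a Lipschitz function $g:Y\to I$, let $A_j[g]$ be obtained by evaluating the coefficients of $A_j$ at $(x,g(x))$. Set
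$$D_g:=\sum_jA_j[g]\partial_t^j\quad\mbox{on }Z:=Y\times\R,\qquad L_g(\tau):=\sum_jA_j[g](i\tau)^j\quad\mbox{on }Y.$$

For large $\tau$ in a conic neighbourhood of the real axis, $L_g(\tau):H^m\to L^2$ is invertible and
\begin{equation}\label{eq:AV}
\sum_{j=0}^m|\tau|^{m-j}\|v\|_{H^j}\lesssim\|L_g(\tau)v\|_{L^2}.
\end{equation}
This is the classical estimate for operators that are elliptic with parameter \cite{AV}. It is proven by freezing coefficients on small balls and patching the inverses, which needs only uniform continuity of the coefficients. In particular, it is uniform for $g$ with bounded Lipschitz norm and values in a compact subset of $I$.

On $\bigoplus_{j=0}^{m-1}H^{m-1-j}(Y)$ consider the companion operator
$$\bA_g(u_0,\ldots,u_{m-1}):=\Big(-u_1,\ldots,-u_{m-1},\sum_{j<m}A_j[g]u_j\Big),$$
with domain $\bigoplus_{j=0}^{m-1}H^{m-j}(Y)$. Eliminating $u_1,\ldots,u_{m-1}$ shows that $\bA_g+i\tau$ is invertible if and only if $L_g(\tau)$ is. It also gives the last column and the diagonal of the inverse:
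\begin{equation}\label{eq:entries}
\begin{aligned}
(\bA_g+i\tau)^{-1}_{j,m-1}&=(i\tau)^jL_g(\tau)^{-1},\\
(\bA_g+i\tau)^{-1}_{j,j}&=L_g(\tau)^{-1}\sum_{k>j}A_k[g](i\tau)^{k-1}.
\end{aligned}
\end{equation}

\begin{definition}
The \emph{indicial roots} of $g$ are the eigenvalues of $\bA_g$, with algebraic multiplicity. We call $g$ \emph{admissible} if none of them is purely imaginary. The indicial roots of $\Sigma$ are those of $f$.
\end{definition}

The resolvent of $\bA_g$ gains one derivative, so it lies in $\mathcal S_p$ for $p>d$. Let $g$ be admissible. Then $\sum|\lambda|^{-p}<\infty$ for $p>d$ by Weyl's inequality. By \eqref{eq:AV}, the roots lie in a closed bisector of angle less than $\pi/2$ around $\R$, and $D_g:H^m(Z)\to L^2(Z)$ is invertible. By a Neumann series, admissibility is an open condition in the supremum norm. Our standing assumption is that $f$ is admissible.

\subsection{The spectral projectors}\label{subsec:proj}

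Set $Z_\pm:=\{\pm(t-f)>0\}$, and let $H^m_0(Z_\pm)\subseteq H^m(Z)$ consist of the sections that vanish on $Z_\mp$. The space of boundary values is
$$\cW:=H^m(Z)/\big(H^m_0(Z_+)\oplus H^m_0(Z_-)\big),$$
with quotient map $\gamma$. Since Lipschitz domains are extension domains, $\gamma$ induces a surjection $H^m(M)\to\cW$. Two $H^m$-sections on opposite sides of $\Sigma$ with the same boundary value glue to an $H^m$-section.

The complementary projectors $D_f^{-1}1_{Z_\mp}D_f$ on $H^m(Z)$ act as $0$ or $1$ on each of $H_0^m(Z_+)$ and $H_0^m(Z_-)$. They therefore descend to bounded complementary projectors on $\cW$:
\begin{equation}\label{eq:chi}
\chi^\pm\gamma u:=\gamma D_f^{-1}(1_{Z_\mp}D_fu).
\end{equation}
The range of $\chi^\pm$ consists of the boundary values of the $H^m$-solutions to $D_fu=0$ on $Z_\pm$.

\begin{proposition}\label{prop:first}
Let $m=1$. The operator $A$ in \eqref{eq:A} is invertible and bisectorial. It has the same eigenvalues as $\bA_f$, with the same algebraic multiplicities. The projector \eqref{eq:chi} is its spectral projector, in the sense that
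$$\chi^+v=\lim_{s\downarrow0}\frac1{2\pi}\int_\R e^{is\tau}(i\tau+A)^{-1}v\,\mathrm d\tau,\qquad v\in H^{1/2}(\Sigma;E).$$
\end{proposition}

\begin{proof}
By ellipticity, $\sigma:=\sigma_D(\mathrm dt-\mathrm df)$ is bounded with bounded inverse. In the bi-Lipschitz coordinates $(x,s)$, where $s=t-f(x)$, we have $D_f=\sigma\partial_s+\bA_f$. Hence $A=\sigma^{-1}\bA_f$ and
$$\sigma(\zeta+A)=e^{\zeta f}(\zeta+\bA_f)e^{-\zeta f},\qquad\zeta\in\C.$$
The factors $e^{\pm\zeta f}$ are entire families of invertible operators on $L^2$ and on $H^1$. So the two pencils have the same singular points, with Jordan chains of the same lengths. Since $|e^{i\tau f}|=1$ for real $\tau$, \eqref{eq:AV} gives $\|(i\tau+A)^{-1}\|\lesssim\langle\tau\rangle^{-1}$. This implies bisectoriality.

Let $u\in H^1(Z)\subseteq C(\R_s;H^{1/2})$ solve $D_fu=0$ on $Z_\pm$, with boundary value $v$. Then $(\partial_s+A)(\pm1_{Z_\pm}u)$ is $v$ times the Dirac measure at $s=0$. The inverse Fourier transform of $(i\tau+A)^{-1}v$ is therefore $\pm1_{Z_\pm}u$. Its limit as $s\downarrow0$ is $v$ for the upper sign and $0$ for the lower sign.
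\end{proof}

\subsection{Fredholm properties}\label{subsec:fred}

The manifold $\hat M:=M\cup Z_-$ is smooth, has a cylindrical end, and does not depend on $f$. Let $\hat D_f$ be equal to $D$ on $M$ and to $D_f$ on $Z_-$.

\begin{proposition}\label{prop:fred}
The realisation $D_\APS$ is closed and Fredholm. Its index equals that of $\hat D_f:H^m(\hat M)\to L^2(\hat M)$, and is locally constant in $f$ for the supremum norm. If $m=1$, then $\dom(D_\APS^*)\subseteq H^1(M)$.
\end{proposition}

\begin{proof}
On the end, the coefficients of $\hat D_f$ are those of $D$ at $(x,\max(t,f(x)))$. They are continuous, and $\hat D_f$ depends norm continuously on $f$. Patching $D_f^{-1}$ on the end with inverses on small balls gives an inverse modulo compact operators. So $\hat D_f$ is Fredholm with locally constant index.

The map $H^m(\hat M)\to L^2(Z_-)$, $u\mapsto(\hat D_fu)|_{Z_-}$, is surjective, as one sees by applying $D_f^{-1}$ and cutting off. Let $\mathcal N$ be its kernel. Then $\hat D_f:\mathcal N\to L^2(M)$ is Fredholm with the same index. Restriction to $M$ maps $\mathcal N$ onto $\dom(D_\APS)$, and is injective because $D_f$ is injective on $H^m(Z)$. This proves the claim on the index. It also shows that the graph norm on $\dom(D_\APS)$ is equivalent to the $H^m$-norm, so $D_\APS$ is closed.

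Let $m=1$ and $v\in\dom(D_\APS^*)$. The functional $u\mapsto\langle Du,v\rangle_M-\langle u,D_\APS^*v\rangle_M$ on $H^1(\hat M)$ vanishes on $\mathcal N$. Hence it equals $-\langle\hat D_fu,v_-\rangle_{Z_-}$ for some $v_-\in L^2(Z_-)$. The section $(v,v_-)\in L^2(\hat M)$ is then a weak solution of a first order elliptic system with Lipschitz leading coefficients and right hand side in $L^2$. By Friedrichs' lemma it lies in $H^1_{\rm loc}$.
\end{proof}

Theorem \ref{thm:1} is now proven. For a closed subspace $B\subseteq\cW$, let $D_B$ denote the restriction of $D$ to $\{u\in H^m(M):\gamma u\in B\}$, equipped with the $H^m$-norm.

\begin{proposition}\label{prop:B}
The operator $D_B$ is Fredholm if and only if $(B,\chi^+\cW)$ is a Fredholm pair in $\cW$. In that case $\ind(D_B)=\ind(D_\APS)+\ind(B,\chi^+\cW)$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:fred}, the range of $D:H^m(M)\to L^2(M)$ has finite codimension $c$. Let $\mathcal K$ be its kernel. Considering $(D,\gamma):H^m(M)\to L^2(M)\oplus\cW/B$, we see that $D_B$ is Fredholm if and only if $\gamma:\mathcal K\to\cW/B$ is. The index of the latter map is then $\ind(D_B)+c$. In particular, $\chi^+\gamma:\mathcal K\to\chi^+\cW$ is Fredholm of index $\ind(D_\APS)+c$.

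For $u\in\mathcal K$ and a cut-off function $\theta$ equal to $1$ near $\Sigma$,
$$\chi^-\gamma u=\gamma D_f^{-1}1_{Z_+}\big([D_f,\theta]u+\theta(D_f-D)u\big).$$
The first term is compact in $u$. The second has arbitrarily small norm if $\theta$ is supported close to $\Sigma$. So $\chi^-\gamma$ is compact on $\mathcal K$, and $\mathcal K\to\cW/B$ is a compact perturbation of the composition $\mathcal K\to\chi^+\cW\to\cW/B$. The second arrow is Fredholm exactly when the pair is, with the same index.
\end{proof}

\section{Spectral asymmetry and the case of smooth boundaries}\label{sec:smooth}

\subsection{The cut-off asymmetry}\label{subsec:cutoff}

We use a regularisation of Pauli-Villars type. Fix $N:=m(d+2)^2$ and $q\in\{2,3\}$, and set
$$p(z)=\sum_{j=0}^Np_jz^j:=\prod_{k=1}^N\frac{z-q^k}{1-q^k},\qquad w:=\sum_jp_j1_{[-q^j,q^j]}.$$
Then $w$ is even, $w=1$ on $[-1,1]$, and the moments of $w$ of order less than $N$ vanish. On $\Theta:=\{\pm q^j:0\leq j\leq N\}$ define $c_{\pm q^j}:=\pm p_j$, so that
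\begin{equation}\label{eq:moments}
c_{-\tau}=-c_\tau\quad\mbox{and}\quad\sum_{\tau\in\Theta}c_\tau\tau^k=0\quad\mbox{for }0\leq k\leq N.
\end{equation}
The function
$$\phi(z):=\frac1\pi\int_\R\frac{w(\tau)}{z+i\tau}\,\mathrm d\tau=\frac2\pi\sum_jp_j\arctan\frac{q^j}z$$
is odd and holomorphic outside $i[-q^N,q^N]$. It is $O(|z|^{-N-1})$ at infinity, and $\phi'(z)=\frac1{\pi i}\sum_\tau c_\tau(z+i\tau)^{-1}$. For admissible $g$ we set
$$\eta_R(g):=\sum_\lambda\phi(\lambda/R),\qquad\tilde\eta_R(g):=\sum_jp_j\eta_{q^jR}(g)=\sum_\lambda\tilde\phi(\lambda/R),$$
where $\tilde\phi(z):=\sum_jp_j\phi(q^{-j}z)$. If $\eta_R$ is a polynomial in $R$ of degree at most $n$ up to $o(1)$, then $\tilde\eta_R$ converges to its constant term. The next lemma is the only reason for allowing two values of $q$. In the definitions of $\beta$, $\beta_R$ and $\tilde\phi$ in the main theorems we take $q=2$.

\begin{lemma}\label{lem:mellin}
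Suppose that for $q=2$ and $q=3$, the function $\eta_R(f)$ is a polynomial in $R$ up to $o(1)$ as $R\to\infty$. Then the eta invariant exists and equals the constant term.
\end{lemma}

\begin{proof}
For $\Re\lambda>0$ and $0<\Re s<1$, an integration by parts gives
$$\int_0^\infty\frac2\pi\arctan(R/\lambda)R^{-s-1}\mathrm dR=\frac{\lambda^{-s}}{s\cos(\pi s/2)}.$$
The corresponding identity for $\phi(\lambda/R)$ has the extra factor $p(q^s)$, and extends analytically to $0<\Re s<N+1$. Since the roots lie in a bisector, we may sum over them:
$$\int_0^\infty\eta_R(f)R^{-s-1}\mathrm dR=\frac{p(q^s)}{s\cos(\pi s/2)}\,\eta(s),\qquad d<\Re s<N+1.$$
The left hand side extends meromorphically to $\Re s>0$ with poles only at integers. Multiplied by $s$, it tends to the constant term as $s\downarrow0$. It remains to note that $p(1)=1$, and that the common zeros of $p(2^s)$ and $p(3^s)$ are positive integers.
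\end{proof}

Let $\dot L_g(\tau):=\sum_j(\partial_tA_j)[g](i\tau)^j$. For a Lipschitz function $\psi$, set
\begin{equation}\label{eq:V}
V_R(g,\psi):=\Tr\Big(\psi\sum_{\tau\in\Theta}c_\tau\dot L_g(R\tau)L_g(R\tau)^{-1}\Big).
\end{equation}

\begin{lemma}\label{lem:variation}
For fixed $R$, the function $\eta_R$ is continuous on the admissible functions in the supremum norm, and
$$\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}\eta_R(g+s\psi)=\frac1{\pi i}V_R(g,\psi).$$
\end{lemma}

\begin{proof}
The operator $\bA_g^{-1}\in\mathcal S_{d+1}$ depends smoothly on $g$ in the supremum norm. The function $z\mapsto\phi(1/(Rz))$ is holomorphic near its spectrum and vanishes to order $N+1$ at $0$. So $\phi(\bA_g/R)$ is a smooth family of trace class operators, with trace $\eta_R(g)$ by Lidskii's theorem. By cyclicity of the trace, the derivative is
$$R^{-1}\Tr\big(\dot\bA\,\phi'(\bA_g/R)\big)=\frac1{\pi i}\Tr\Big(\dot\bA\sum_\tau c_\tau(\bA_g+iR\tau)^{-1}\Big).$$
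The only nonzero row of $\dot\bA$ is the last, with entries $\psi(\partial_tA_j)[g]$. Now use the first formula in \eqref{eq:entries}.
\end{proof}

\subsection{The index formula for smooth boundaries}

We use the standard structure of local heat expansions and of the calculus with parameter, see \cite{GiBook,Sh}. By a \emph{local density} we mean a finite sum of monomials \eqref{eq:monomial} whose coefficients are as in Theorem \ref{thm:2} and are supported in charts. For the moment we put no restriction on the individual orders $|\mu_l|$.

\begin{theorem}\label{thm:smooth}
There is a local density $\beta[f]$ of weight at most $d$ with the following property. For every smooth admissible $f$, the function $\eta_R(f)$ is a polynomial in $R$ of degree at most $n$ up to $o(1)$, and \eqref{eq:main} holds. If $n$ is odd, then $\alpha_D=0$ and $\beta=0$.
\end{theorem}

\begin{proof}
\emph{Step 1: the heat trace.} Choose $\kappa\in C^\infty(\R)$ with $\kappa(s)=s$ for $s\geq0$ and $\kappa(s)=0$ for $s\leq-1$. For small $\delta>0$ set
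$$G_\delta(x,t):=f(x)+\delta\,\kappa\big((t-f(x))/\delta\big).$$
On the end of $\hat M$, evaluate the coefficients of $D$, the metrics and the density at $(x,G_\delta(x,t))$. This gives a smooth elliptic operator $\hat D$, equal to $D$ on $M$ and to $D_f$ for $t\leq f-\delta$. It is norm close to $\hat D_f$, so its index is $\ind(D_\APS)$.

Let $\Delta_+:=\hat D^*\hat D$ and $\Delta_-:=\hat D\hat D^*$. Let $\Pi_\pm$ be the projectors onto their kernels, and $Q$ the generalised inverse of $\hat D$. We have $e^{-\epsilon\Delta_+}=\Pi_++e^{-\epsilon\Delta_+}Q\hat D$ and $e^{-\epsilon\Delta_-}=\Pi_-+\hat De^{-\epsilon\Delta_+}Q$. Hence, for a compactly supported cut-off function $\theta$,
$$\Tr(\theta e^{-\epsilon\Delta_+})-\Tr(\theta e^{-\epsilon\Delta_-})=\Tr(\theta\Pi_+)-\Tr(\theta\Pi_-)+\Tr\big([\hat D,\theta]e^{-\epsilon\Delta_+}Q\big).$$
Take $\theta=\theta(t)$ equal to $1$ near $M$, and translate its transition region to $t=-\infty$. The first two terms on the right tend to the index.

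Fix $t_0<\min f-1$. On $t\leq t_0$, Duhamel's formula shows that the heat kernels differ from those of $D_f$ by $O(\epsilon^\infty\langle t\rangle^{-\infty})$, with all derivatives. After translating back, $[\hat D,\theta]e^{-\epsilon\Delta_+}$ therefore converges in trace norm to its analogue for $D_f$. The translates of $Q$ converge weakly to $D_f^{-1}$, since they are bounded into $H^m$ and any weak limit is a right inverse of $D_f$. Write $L=L_f$ and $\epsilon=R^{-2m}$. We have $[D_f,\theta]=-i\theta'L'(D_t)$ up to terms with higher derivatives of $\theta$, and these derivatives have integral zero. So the last term tends to $H_R/2$, where
$$H_R:=\frac1{\pi i}\int_\R\Tr\big(e^{-R^{-2m}L^*L}L^{-1}L'\big)(\tau)\,\mathrm d\tau.$$

For a translation invariant elliptic operator, the difference of the two pointwise heat traces has integral zero over each slice $Y\times\{t\}$. Indeed, this integral is $\frac1{2\pi}\int\ind L(\tau)\,\mathrm d\tau$, and $\ind L(\tau)=0$ by \eqref{eq:AV}. Thus the region $t\leq t_0$ contributes $O(R^{-\infty})$ to the left hand side. By the local heat expansion, $H_R$ is a polynomial in $R$ of degree at most $n$ up to $o(1)$. Its constant term $H$ satisfies
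\begin{equation}\label{eq:step1}
\ind(D_\APS)=\int_M\alpha_D+\int_{t_0<t<f}\alpha_{\hat D}-\frac H2.
\end{equation}

\emph{Step 2: comparison of the two regularisations.} The diagonal entries in \eqref{eq:entries} add up to $-iL^{-1}L'$. Integrated against $w(\tau/R)$, they become pseudodifferential operators of order less than $-d$, whose trace is the same on every Sobolev space. Therefore
$$\eta_R(f)=\frac1{\pi i}\Tr\int_\R w(\tau/R)L^{-1}L'(\tau)\,\mathrm d\tau.$$
Write $\zeta=(\xi,\tau)$. In a chart, $L^{-1}L'$ has a symbol with parameter $\sum_j b_j(x,\zeta)$, with $b_j$ homogeneous of degree $-1-j$. The operator $e^{-R^{-2m}L^*L}$ has the symbol $\sum_kR^{-k}e_k(x,\zeta/R)$, with $e_k$ Schwartz in $\zeta$ and $e_0(x,0)=1$. The usual recursions show that $b_j$ and $e_k$ are polynomials in the derivatives of $f$, of weight at most $j$ and $k$ respectively. They also show that
\begin{equation}\label{eq:parity}
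b_j(x,-\zeta)=(-1)^{j+1}b_j(x,\zeta),\qquad e_k(x,-\zeta)=(-1)^ke_k(x,\zeta).
\end{equation}

Let $\theta$ now run through a partition of unity on $Y$. Let $\omega(\zeta)$ be smooth, zero near $0$ and equal to $1$ for $|\zeta|\geq1$. Subtract from $L^{-1}L'$ the operators with symbols $\theta\omega b_j$, $j\leq d$. The remainder has trace norm $O(\langle\tau\rangle^{-2})$, so it contributes $o(1)$ to $H_R-\eta_R$. Up to $o(1)$ and the factor $(\pi i)^{-1}(2\pi)^{-d}$, the symbol $\theta\omega b_j$ contributes to $H_R$ the $x$-integral of a finite sum of terms
$$R^{-l}\int\tr\big(e(\zeta/R)\,\omega(\zeta)\,b(\zeta)\big)\,\mathrm d\zeta,$$
where $e=\frac1{\mu!}\partial_\xi^\mu e_k$, $b=D_x^\mu(\theta b_j)$ and $l=k+|\mu|$. Its contribution to $\eta_R$ is a single such term, with $l=0$ and $e=w(\tau)$, where the $\tau$-integral is taken first.

For $j<d$, such a term equals
$$R^{d-j-l}\int\tr(eb)-R^{-l}\int(1-\omega)\tr(e(0)b)+o(1).$$
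The second summand matters only for $l=0$, and then it cancels in $H_R-\eta_R$. For $j=d$, the terms with $l\geq1$ are $O(R^{-1}\log R)$, and the difference of the two terms with $l=0$ tends to $\int\tr((e_0-w)b)$. We conclude that $\eta_R$ is a polynomial up to $o(1)$. By Lemma \ref{lem:mellin}, $-H/2=-\eta/2+\int_Y\beta_1$, where
$$\beta_1:=\frac i{(2\pi)^n}\sum_\theta\int_{\R^n}\tr\Big(\sum_{|\mu|+k+j=d}\frac1{\mu!}\partial_\xi^\mu e_k\,D_x^\mu(\theta b_j)-w(\tau)\theta b_d\Big)\mathrm d\zeta\,\mathrm dx.$$
The $\zeta$-integral converges absolutely, and $\beta_1$ is a local density of weight at most $d$. If $n$ is odd, the integrand is odd in $\zeta$ by \eqref{eq:parity}, so $\beta_1=0$. The Atiyah-Singer density of any differential operator vanishes in odd dimensions by the same parity. This finishes the proof for odd $n$.

\emph{Step 3: the collar integral.} For a function $G(x,t)$, let $\alpha[G]$ be the Atiyah-Singer density of the data evaluated at $(x,G(x,t))$. It is a polynomial of weight at most $n$ in the $(x,t)$-derivatives of $G$, with local coefficients evaluated at $(x,G)$. Write
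$$\alpha_{\hat D}=\alpha[G_\delta]=\alpha'+\alpha'',$$
where $\alpha'(\cdot,t)$ is the density of the translation invariant data defined by the function $G_\delta(\cdot,t)$ on $Y$. Every monomial of $\alpha''$ contains a $t$-derivative of $G_\delta$, and hence at most $d$ derivatives in $x$.

Let $a(\cdot,t)$ be the density $\alpha[G]$ for the constant function $G=t$. By Step 1, both $\alpha'$ and $a$ have integral zero over each slice. They coincide for $t\geq f$, so
$$\int_{t_0<t<f}\alpha'=\int_Y\int_0^{f(x)}a(x,t)\,\mathrm dt.$$
Differentiate the identity $\int_Y\alpha[t+s\psi]=0$ at $s=0$, and integrate by parts in the terms with more than one derivative on $\psi$. This gives $\int_Y(\psi\,\partial_ta+v\cdot\mathrm d\psi)=0$ for a locally computed vector density $v(x,t)$. So $\partial_ta=\operatorname{div}_xv$. Integrating by parts in $t$ and then in $x$, we find
$$\int_Y\int_0^fa\,\mathrm dt=\int_Y\beta_2,\qquad\beta_2:=f\,\big(a(x,f)+v(x,f)\cdot\mathrm df\big).$$

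By \eqref{eq:step1}, the remaining integral $\int_{f-\delta<t<f}\alpha''$ does not depend on $\delta$. Substitute $t=f(x)+\delta u$, with $-1\leq u\leq0$. A derivative $\partial_x^\mu\partial_t^jG_\delta$ becomes a Laurent polynomial in $\delta$, whose coefficients have weight at most $|\mu|$ in $f$. Taylor expand in $\delta$ the local coefficients, which are evaluated at $(x,f+\delta\kappa(u))$. Since the integral is constant, it equals the $\delta^0$-term of its expansion. After integration in $u$, this term is $\int_Y\beta_3$ for a local density $\beta_3$ of weight at most $d$. We set $\beta:=\beta_1+\beta_2+\beta_3$.
\end{proof}

\section{The eta invariant of a rough boundary}\label{sec:rough}

Throughout this section, $h:=1/R$ is small. The functions $g$ and $\psi$ range over sets that are bounded in the Lipschitz norm, and $g$ takes values in a fixed compact subset of $I$. For small $h$, the inverses in \eqref{eq:V} exist by \eqref{eq:AV}, whether or not $g$ is admissible.

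\subsection{Preliminaries}\label{subsec:prelim}

Set $\ell(\tau):=h^mL_g(\tau/h)$ and $\dot\ell(\tau):=h^m\dot L_g(\tau/h)$. These are polynomials in $\tau$ and $h\partial_x$ with bounded coefficients. By \eqref{eq:AV}, for $\tau\in\Theta$ the operator $\ell(\tau)^{-1}$ is uniformly bounded from $L^2$ to the semiclassical Sobolev space of order $m$.

By \eqref{eq:moments}, summation against $c_\tau$ is a linear combination of divided differences of order $N+1$ with nodes in $\Theta$. By the Leibniz rule for divided differences, the operator
$$\mathcal G:=\sum_\tau c_\tau\dot\ell(\tau)\ell(\tau)^{-1}$$
is therefore a fixed linear combination of products
\begin{equation}\label{eq:word}
P_0\ell(\tau_0)^{-1}P_1\ell(\tau_1)^{-1}\cdots P_l\ell(\tau_l)^{-1},\qquad\tau_i\in\Theta.
\end{equation}
Here $P_0$ is a divided difference of $\dot\ell$. The operators $P_1,\ldots,P_l$ are divided differences of $\ell$ of positive order, so they are differential operators of order at most $m-1$. Since $\ell$ has degree $m$ in $\tau$, we have $l+1\geq N/m$, and hence $l\geq(d+1)(d+2)$. Each of the last $l$ factors $P_i\ell(\tau_i)^{-1}$ lies in $\mathcal S_{d+1}$.

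We now pass to $\R^d$. By a partition of unity we may assume that $\psi$ is supported in a small coordinate ball over which $E$ is trivial. Replace $g$ by $\theta g$, where $0\leq\theta\leq1$ is a cut-off function in the chart. Replace each coefficient $a(x,t)$ of $D$ by $a(\iota(x),t)$, where $\iota$ is a smooth map from $\R^d$ into the chart which is constant near infinity. We take $\theta=1$ and $\iota=\mathrm{id}$ on a larger ball. The estimate \eqref{eq:AV} holds for the resulting operators on $\R^d$, by the same proof.

This replacement changes $V_R=\Tr(\psi\mathcal G)$ by $O(h^\infty)$. Indeed, conjugation by $e^{\epsilon\varphi/h}$, with $\varphi$ smooth and $\epsilon$ small, is a small perturbation of $\ell(\tau)$. So $\ell(\tau)^{-1}$ is $O(h^\infty)$ between sets at positive distance. By the resolvent identity, the inverses on $Y$ and on $\R^d$ then agree up to $O(h^\infty)$ inside the larger ball. Insert nested cut-off functions between the factors of \eqref{eq:word}. Each error term contains one factor of size $O(h^\infty)$, and at least $d+1$ others whose $\mathcal S_{d+1}$-norms are polynomially bounded in $1/h$.

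\subsection{An expansion in finite differences}

Let $\cE$ denote the Banach space of functions $\Phi(y_0,\ldots,y_j)$, with $y_l\in\R^d$, for which $\langle y\rangle^{-2d-4}\Phi$ is bounded and uniformly H\"older continuous of exponent $1/2$.

\begin{proposition}\label{prop:expansion}
There are functionals $K_{ij}(z,t)\in\cE^*$, smooth in $(z,t)$ and computed from the jet of $D$ at $(z,t)$, such that
\begin{multline}\label{eq:expansion}
V_R(g,\psi)=\\
\sum_{i+j\leq d}h^{i-d}\int_{\R^d}\Big\langle K_{ij}(z,g(z)),\,\psi(z+hy_0)\prod_{l=1}^j\delta_{hy_l}g(z)\Big\rangle\,\mathrm dz+O(h),
\end{multline}
uniformly in $g$ and $\psi$. Moreover, we can take $K_{00}=0$ and $K_{01}=0$, and
\begin{equation}\label{eq:odd}
\langle K_{02},u(-y_1)u(-y_2)\rangle=-\langle K_{02},u(y_1)u(y_2)\rangle
\end{equation}
for every bounded Lipschitz function $u$.
\end{proposition}

\begin{proof}
Choose an even $\varrho\in C_c^\infty(\R^d)$ with integral $1$. Then
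$$\Tr(\psi\mathcal G)=h^{-d}\int\Tr\big(\varrho((x-z)/h)\,\psi\,\mathcal G\big)\,\mathrm dz,$$
and only $z$ in a fixed compact set contribute. Fix $z$, substitute $x=z+hy$, and set $t:=g(z)$ and $u(y):=\delta_{hy}g(z)$. Then $|u(y)|\lesssim h|y|$ and
$$\ell(\tau)=\sum_{|\mu|+k\leq m}h^{m-|\mu|-k}a_{\mu k}(z+hy,t+u(y))\,\partial_y^\mu(i\tau)^k.$$
Let $\ell_0(\tau)$ be the constant coefficient operator obtained by setting $h=0$ and $u=0$. Taylor expand the coefficients of $\ell$ and of the $P_i$ in the two variables $(h,u)$, to total degree $d$. The Taylor coefficients are polynomials in $y$, and the remainders are $O(h^{d+1}\langle y\rangle^{d+1})$. Next, iterate the identity $\ell^{-1}=\ell_0^{-1}-\ell_0^{-1}(\ell-\ell_0)\ell^{-1}$ a total of $d+1$ times.

For each $K$, the inverses $\ell^{-1}$ and $\ell_0^{-1}$ are uniformly bounded from $\langle y\rangle^KL^2$ to $\langle y\rangle^KH^m$, as conjugation by $\langle\epsilon y\rangle^K$ shows. Hence each factor $P_i\ell(\tau_i)^{-1}$ has an expansion in monomials of total degree at most $d$ in $(h,u)$. The remainder is $O(h^{d+1})$ as an operator $\langle y\rangle^KL^2\to\langle y\rangle^{K+K_0}L^2$, for a fixed $K_0$. For $i\geq1$ the expansion holds in $\mathcal S_{d+1}$, because the inclusion $H^1\to\langle y\rangle^{K}L^2$ lies in $\mathcal S_{d+1}$ for large $K$. The factor $\varrho(y)$ on the left absorbs the weights. So $\varrho\psi\mathcal G$ has such an expansion in trace norm, with remainder $O(h^{d+1})$.

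Consider a term of degree $i$ in $h$ and $j$ in $u$. Commute the polynomials in $y$ to the left, and write out the matrix trace. We obtain $h^i$ times a finite sum of scalar traces
$$\Tr\big(\varrho(y)y^\nu\psi(z+hy)\,s_0(D_y)\,u\,s_1(D_y)\cdots u\,s_j(D_y)\big).$$
The $s_l$ are symbols of order at most $0$, smooth in $(z,t)$. At least $(d+1)(d+2)$ factors of order $-1$ from \eqref{eq:word} are distributed among these $j+1\leq d+1$ symbols. So one of them has order at most $-d-2$. Lemma \ref{lem:kernel} now gives the functionals $K_{ij}$ and \eqref{eq:expansion}.

The terms with $i=0$ involve only the principal part of $D$, with coefficients $a_{\mu k}(z,t+u(y))$. The reflection $(y,\tau)\mapsto(-y,-\tau)$ multiplies both $\ell$ and $\dot\ell$ by $(-1)^m$, and replaces $u(y)$ by $u(-y)$. Since $c_{-\tau}=-c_\tau$ and $\varrho$ is even, each of these terms changes sign when $u$ and $\psi(z+h\,\cdot)$ are reflected. This proves \eqref{eq:odd}. The functional $K_{00}$ is a multiple of $\varrho(y_0)$, so it is also even and must vanish.

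Finally, let $S_k(\xi,\tau)$ be the symbol of $(\partial_t^k\ell_0)\ell_0^{-1}$. The term of $\mathcal G$ with $(i,j)=(0,1)$ is
$$\sum_\tau c_\tau\big(uS_2(D_y,\tau)-S_1(D_y,\tau)\,u\,S_1(D_y,\tau)\big).$$
Thus $K_{01}=\varrho(y_0)\kappa(y_0-y_1)$, where the distribution $\kappa$ has the Fourier transform
$$\hat\kappa(\xi')=\mathrm{const}-(2\pi)^{-d}\int\sum_\tau c_\tau\tr\big(S_1(\xi+\xi',\tau)S_1(\xi,\tau)\big)\,\mathrm d\xi.$$
The integral converges absolutely by \eqref{eq:moments}. The substitution $\xi\mapsto\xi-\xi'$ and cyclicity of $\tr$ show that $\hat\kappa$ is even. It is also odd, because $S_k(-\xi,-\tau)=S_k(\xi,\tau)$. So $K_{01}=0$.
\end{proof}

\subsection{Asymptotics of the variation}

We call a set of functions \emph{tame} if it is bounded in the Lipschitz norm and relatively compact in $H^r$. On $\R^d$ we also require the supports to lie in a common compact set. Recall that $H^r\cap L^\infty$ is an algebra on which smooth functions act continuously by composition, with bounds involving finitely many of their derivatives \cite{RS}. Hence products preserve tameness, as do the maps $g\mapsto e(\cdot,g)$ for $e\in C_c^\infty$.

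\begin{theorem}\label{thm:rough}
The function $V_R(g,\psi)$ is a polynomial in $R$ of degree at most $d$ up to $o(1)$, uniformly for $g$ and $\psi$ in tame sets.
\end{theorem}

\begin{proof}
We work on $\R^d$ as in Subsection \ref{subsec:prelim}. On the relevant compact set of points $(z,t)$, expand $K_{ij}$ in a Fourier series
$$K_{ij}(z,t)=\sum_\nu e_\nu(z,t)K_{ij\nu}.$$
Here $e_\nu$ is an exponential times a fixed cut-off function, and the norms of $K_{ij\nu}\in\cE^*$ decrease rapidly. The functionals $K_{02\nu}$ inherit \eqref{eq:odd}. The norms of $e_\nu(\cdot,g)$ in $\mathrm{Lip}\cap H^r$ grow polynomially in $\nu$. By the bounds in Lemma \ref{lem:correlation} and dominated convergence, it suffices to treat each $\nu$ separately.

Write $\psi(z+hy_0)=\psi(z)+\delta_{hy_0}\psi(z)$ in \eqref{eq:expansion}. After relabelling the variables, each resulting term has the form
\begin{equation}\label{eq:term}
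h^{i-d}\langle K_{ij\nu},\Lambda(h\,\cdot)\rangle,\qquad\Lambda(y):=\int g_0\,\delta_{y_1}g_1\cdots\delta_{y_J}g_J\,\mathrm dz.
\end{equation}
Here $J\in\{j,j+1\}$ and the $g_l$ lie in tame sets. If $J=j$, then $g_1=\cdots=g_J=g$. It suffices to expand $\Lambda(h\,\cdot)$ in powers of $h$ up to $o(h^{d-i})$ in $\cE$. Set $k:=2r-2$, so that $k+3\geq d$. There are four cases.
\begin{itemize}
\item If $J=0$, then $\Lambda$ is constant.
\item If $J\geq1$ and $i+J\geq3$, Lemma \ref{lem:correlation}(a) gives an expansion to order $J+k\geq d-i$.
\item If $i=J=1$, Lemma \ref{lem:correlation}(b) gives an expansion to order $2+k\geq d-1$.
\item In the remaining case $i=0$ and $J\leq2$. Since $K_{00}$ and $K_{01}$ vanish, we have $J=j=2$. By \eqref{eq:odd} we may replace $\Lambda$ by its odd part, and Lemma \ref{lem:correlation}(c) gives an expansion to order $3+k\geq d$.\qedhere
\end{itemize}
\end{proof}

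\subsection{Proofs of the index formulas}\label{subsec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The assumption says that $f\in\mathrm{Lip}\cap H^r$. Mollifying in charts gives smooth functions $f_0,f_1,\ldots$ with bounded Lipschitz norms, converging to $f$ uniformly and in $H^r$. The set $\mathcal F:=\{f,f_0,f_1,\ldots\}$ is tame. After discarding finitely many terms, we may assume that its convex hull consists of admissible functions, all giving the same index. For $g\in\mathcal F$, Lemma \ref{lem:variation} gives
\begin{equation}\label{eq:path}
\eta_R(g)=\eta_R(f_0)+\frac1{\pi i}\int_0^1V_R\big(f_0+s(g-f_0),g-f_0\big)\,\mathrm ds.
\end{equation}
By Theorems \ref{thm:smooth} and \ref{thm:rough}, this is a polynomial in $R$ up to $o(1)$, uniformly on $\mathcal F$. By Lemma \ref{lem:mellin}, the eta invariant $\eta[g]$ exists for every $g\in\mathcal F$. It is the uniform limit on $\mathcal F$ of the continuous functions $\tilde\eta_R$. Therefore $\eta[f_\nu]\to\eta[f]$.

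Formula \eqref{eq:main} holds for each $f_\nu$ by Theorem \ref{thm:smooth}. The index is constant and the interior integrals converge. This proves the theorem for odd $n$. For even $n$, the number $r$ is an integer and $d\leq2r+1$. By Lemma \ref{lem:normal} we can bring $\beta$ to the stated form without changing its integral for smooth boundaries. The same lemma shows that $\beta[f]$ is then integrable and that $\int\beta[f_\nu]\to\int\beta[f]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
Let $f$ be Lipschitz. Choose a smooth $f_0$ so close to $f$ that the segment between them is admissible. Then \eqref{eq:path} holds for $g=f$. Let $v_R(g,\psi)$ be the density on $Y$ obtained by adding up the integrands in \eqref{eq:expansion}, including their powers of $h$, over all $i$, $j$ and all charts. Set
$$\beta_R:=\beta[f_0]+\int_{f_0}^f\alpha_D\,\mathrm dt+\frac1{2\pi i}\sum_jp_j\int_0^1v_{q^jR}\big(f_0+s(f-f_0),f-f_0\big)\,\mathrm ds.$$
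Let $M_0$ be the domain bounded by the graph of $f_0$. By \eqref{eq:path} and Proposition \ref{prop:expansion},
$$\int_M\alpha_D+\int_Y\beta_R-\frac12\tilde\eta_R(f)=\int_{M_0}\alpha_D+\int_Y\beta[f_0]-\frac12\tilde\eta_R(f_0)+O(R^{-1}).$$
The right hand side tends to $\ind(D_\APS)$ by Theorem \ref{thm:smooth} and Proposition \ref{prop:fred}.

Now let $M$ have corners. Locally $f=\max(f^1,\ldots,f^k)$, where the $f^l$ are smooth and the covectors $\mathrm dt-\mathrm df^l$ are independent. So the differences $f^l-f^k$, $l<k$, can be taken among the coordinates on $Y$. In such charts, the functions $g_l$ in \eqref{eq:term} are continuous, and smooth on each closed cone of a polyhedral fan.

For $y$ in a cube around $0$, the function $\Lambda(y)$ is then a finite sum of fibre integrals of smooth functions over polytopes in $(z,y)$-space. Triangulate so that the projection to $y$ is simplicial and $0$ is a vertex \cite{RoSa}. Over a top-dimensional simplex of the base, the fibre of a simplex is a product of fixed simplices scaled by the barycentric coordinates of $y$. Hence $\Lambda$ is smooth on each closed simplex of the base, with bounds in terms of the piecewise derivatives of the $g_l$.

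Since $\Lambda$ is continuous, its Taylor terms at $0$ on these simplices fit together to continuous, piecewise polynomial, homogeneous functions $\Lambda_l$. As $\Lambda$ is also bounded and Lipschitz, $\Lambda-\sum_{l\leq d}\Lambda_l$ is $O(|y|^{d+1})$ for all $y$, with gradient $O(|y|^d)$. So $\Lambda(h\,\cdot)$ has an expansion up to $O(h^{d+1})$ in $\cE$. Summing over $\nu$ as before, we see from \eqref{eq:path} that $\eta_R(f)$ is a polynomial up to $o(1)$. By Lemma \ref{lem:mellin}, the eta invariant exists and $\tilde\eta_R(f)\to\eta$.
\end{proof}

\section{Sharpness of the regularity assumption}\label{sec:sharp}

In this section we prove Theorem \ref{thm:3}. Thus $d\geq4$. Increasing $r'$ if necessary, we assume that $r'$ is not an integer and that $1<r'<(d-1)/2$.

\subsection{The example}

Let $x_1\in S^1=\R/2\pi\mathbb Z$, and let $x'$ range over a small flat torus of dimension $d-1$. Consider the metric
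$$\mathrm dt^2+\mathrm dx_1^2+e^{2t}|\mathrm dx'|^2,$$
with a spin structure that is antiperiodic in $x_2$. In a frame parallel along $\partial_t$, the Dirac operator is Clifford multiplication by $\mathrm dt$ composed with
$$\partial_t+\mu_0+\gamma_1D_{x_1}+e^{-t}\sum_{j\geq2}\gamma_jD_{x_j},\qquad\mu_0:=\frac{d-1}2.$$
Here the $\gamma_j$ are anticommuting self-adjoint involutions.

Let $\mathcal U$ be the set of real functions $\rho$ with $\|\rho-1\|_{C^1}<1/2$ that lie in the closure of $C^\infty(S^1)$ in $C^{r'}(S^1)$. This is a Baire space. For $\rho\in\mathcal U$ take
$$M:=\{-\log\rho(x_1)\leq t\leq2\},$$
with $T=\pm\partial_t$ near the two boundary components. On the lower component, $\bA_f=B+\mu_0$, where
$$B:=\gamma_1D_{x_1}+\rho(x_1)\sum_{j\geq2}\gamma_jD_{x_j}$$
is self-adjoint. On the Fourier mode $\xi'$, the operator $B$ anticommutes with $\gamma_1\sum_{j\geq2}\xi_j\gamma_j$, so its spectrum is symmetric. On this mode, $B^2$ is a sum of equally many copies of the two operators
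\begin{equation}\label{eq:schr}
D_{x_1}^2+\rho^2|\xi'|^2\pm\rho'|\xi'|.
\end{equation}
If the torus is small enough, then all $|\xi'|$ are large and $|B|>2\mu_0$. For the same reason the upper component is admissible. It is smooth, so its eta function is meromorphic on $\Re s>0$ and we can ignore it.

With $\zeta_\rho(s):=\Tr|B|^{-s}$, the binomial series gives
$$\eta(s)=\sum_{j\ \rm odd}\binom{-s}j\mu_0^j\,\zeta_\rho(s+j).$$
Solving for the first term and inducting over half-planes, we see that if $\eta$ is meromorphic on $\Re s>0$, then $\zeta_\rho$ is meromorphic on $\Re s>1$. Theorem \ref{thm:3} therefore follows from the next proposition.

\subsection{Failure of the meromorphic extension}

\begin{proposition}
The set of $\rho\in\mathcal U$ for which $\zeta_\rho$ extends meromorphically to $\Re s>1$ is meagre.
\end{proposition}

\begin{proof}
Let $b$ be the Brownian bridge on $[0,1]$ with variance $2s(1-s)$, and let a bar denote the average over $[0,1]$. Set
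\begin{align*}
\Psi(u,v)&:=\int_{\R^{d-1}}e^{-u|\xi|^2}\cosh(v|\xi|)\,\mathrm d\xi,\\
\Xi_\rho(h)&:=\mathbb E\int_{S^1}\Psi\big(\overline{\rho^2(x+hb)},\,h\,\overline{\rho'(x+hb)}\big)\,\mathrm dx.
\end{align*}
Apply the Feynman-Kac formula to \eqref{eq:schr}, and then Poisson summation in $\xi'$. The paths winding around $S^1$ and the nonzero dual lattice points contribute $O(h^\infty)$. So $\Tr e^{-h^2B^2}=c\,h^{-d}\Xi_\rho(h)+O(h^\infty)$, uniformly on $\mathcal U$, with $c>0$. Consequently
\begin{equation}\label{eq:zeta}
\Gamma(s/2)\zeta_\rho(s)=2c\int_0^1h^{s-d-1}\Xi_\rho(h)\,\mathrm dh+\mathcal R_\rho(s),
\end{equation}
where $\mathcal R_\rho$ is entire, and locally bounded uniformly in $\rho$. For smooth $\rho$ the function $\Xi_\rho$ is smooth, and the integral is continued by subtracting a Taylor polynomial at $0$.

Fix $\sigma_0\in(1,d-2r')$. Consider the rectangles $\mathcal O=\{\sigma_0<\Re s<d+1,\ y_1<\Im s<y_2\}$ with rational $0<y_1<y_2$. For $K\in\mathbb N$, let $\mathcal U_{K,\mathcal O}$ be the set of $\rho$ for which $\zeta_\rho$ extends holomorphically to $\mathcal O$ with $|\zeta_\rho|\leq K$. These countably many sets cover the set in the statement. They are closed in $\mathcal U$ by Montel's theorem, since $\zeta_\rho(s)$ is continuous in $\rho$ for $\Re s>d$. It remains to show that they have empty interior.

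Suppose that $\mathcal U_{K,\mathcal O}$ contains a ball, which we may take to have a smooth centre $\rho$. For a small fixed $\epsilon>0$ and all $\nu\in\mathbb N$, the ball contains
$$\rho_\pm:=\rho\pm a\cos\nu x,\qquad a:=\epsilon\nu^{-r'}.$$
For $0\leq H\leq\nu$ set
$$\Upsilon_\nu(H):=a^{-2}(\Xi_{\rho_+}+\Xi_{\rho_-}-2\Xi_\rho)(H/\nu).$$
Since $a\nu$ is bounded, Taylor's formula in $a$ gives $|\Upsilon_\nu(H)|\lesssim1+H^2$.

Now let $\nu\to\infty$. Then $a\to0$ and $H/\nu\to0$, and the phase $\nu x$ is averaged out. So $\Upsilon_\nu$ converges locally uniformly, with all derivatives, to the phase average of the second $a$-derivative at $a=0$. Since $\Psi$ is even in $v$, the limit is
$$\Upsilon(H)=\int_{S^1}\Big(\Psi_u+\big(2\rho^2\Psi_{uu}+\tfrac12H^2\Psi_{vv}\big)\,\mathbb E\Big|\int_0^1e^{iHb(s)}\mathrm ds\Big|^2\Big)\mathrm dx,$$
with the derivatives of $\Psi$ taken at $(\rho(x)^2,0)$. Evaluating the Gaussian expectation, we get
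$$\Upsilon(H)=C_0+(C_1+C_2H^2)\int_0^1e^{-H^2s(1-s)}\,\mathrm ds,\qquad C_1,C_2>0.$$
The last integral is a nonzero entire function that tends to $0$ along $\R$, so it is not rational. Hence the entire function $\Upsilon$ is not a polynomial.

The Mellin transform $\mathcal M(s):=\int_0^\infty H^{s-d-1}\Upsilon(H)\,\mathrm dH$, continued at $H=0$ as above, is meromorphic for $\Re s<d-2$. Its residue at $s=d-l$, for $l>2$, is the $l$-th Taylor coefficient of $\Upsilon$. So $\mathcal M$ is not identically zero, and we can choose $s\in\mathcal O$ with $\Re s<d-2r'<d-2$ and $\mathcal M(s)\neq0$. By \eqref{eq:zeta} and dominated convergence,
$$\Gamma(s/2)\big(\zeta_{\rho_+}+\zeta_{\rho_-}-2\zeta_\rho\big)(s)=2c\,\epsilon^2\nu^{d-2r'-s}\big(\mathcal M(s)+o(1)\big)+O(1).$$
The right hand side is unbounded as $\nu\to\infty$, while the left hand side is bounded by $4K|\Gamma(s/2)|$. This is a contradiction.
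\end{proof}

\begin{remark}
Theorem \ref{thm:3} shows that the exponent in Theorem \ref{thm:2} cannot be lowered for the class of operators and connections considered there. Particular pairs $(D,\nabla)$ may need less. In the example the asymmetry comes from the term $\mu_0$, which a different connection would remove.
\end{remark}

\appendix
\section{Lemmas on multilinear integrals}\label{app}

\begin{lemma}\label{lem:kernel}
Let $s_0,\ldots,s_j$ be symbols of order $0$ on $\R^d$, one of which has order $-d-2$. Let $\check s_l$ be their convolution kernels, and let $\varrho\in C_c^\infty(\R^d)$. Then
$$K:=\varrho(y_0)\,\check s_0(y_0-y_1)\cdots\check s_j(y_j-y_0)$$
defines an element of $\cE^*$, with norm bounded by finitely many symbol seminorms. For bounded Lipschitz functions $u_l$,
$$\langle K,u_0\otimes\cdots\otimes u_j\rangle=\Tr\big(\varrho u_0s_0(D_y)u_1\cdots u_js_j(D_y)\big).$$
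\end{lemma}

\begin{proof}
The kernel of the symbol of order $-d-2$ is bounded and Lipschitz, and we absorb it into the test function $\Phi$. As variables of integration we use $y_0$ and the arguments of the other $j$ kernels. Decompose each of these $j$ symbols dyadically. The pieces $\check s_{l,\nu}$ satisfy $\int\langle2^\nu y\rangle^L|\check s_{l,\nu}(y)|\,\mathrm dy\leq C_L$ for all $L$, and have integral zero for $\nu\geq1$. Using this cancellation in the variable with the largest index, we see that the term with indices $\nu_1,\ldots,\nu_j$ is $O(2^{-\max_l\nu_l/2}\|\Phi\|_\cE)$. These bounds are summable, and the sum defines $K$.

The trace formula is clear for the dyadic truncations of the symbols. The truncated multipliers and their adjoints converge strongly on polynomially weighted $L^2$-spaces. The multiplier of order $-d-2$ is of trace class from $L^2$ to $\langle y\rangle^LL^2$ for large $L$. So we may pass to the limit.
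\end{proof}

In the next lemma $k:=2r-2$, which is a nonnegative integer. We say that a function $\Lambda$ has an \emph{expansion to order $L$} if $\Lambda(h\,\cdot)=\sum_{l\leq L}h^l\Lambda_l+o(h^L)$ in $\cE$ as $h\downarrow0$.

\begin{lemma}\label{lem:correlation}
Let $1\leq J\leq d+1$, let $g_0,\ldots,g_J$ range over tame sets of functions on $\R^d$, and let $\Lambda$ be as in \eqref{eq:term}. The following hold uniformly.
\begin{enumerate}[(a)]
\item $\Lambda$ has an expansion to order $J+k$.
\item If $J=1$, then $\Lambda$ has an expansion to order $2+k$.
\item If $J=2$ and $g_1=g_2$, then $\Lambda(y)-\Lambda(-y)$ has an expansion to order $3+k$.
\end{enumerate}
In each case the coefficients, and $h^{-L}$ times the remainder, are bounded by a constant times $\prod_l\|g_l\|_{\mathrm{Lip}\cap H^r}$.
\end{lemma}

\begin{proof}
For $v_0,\ldots,v_J\in L^\infty\cap H^{k/2}$, consider the correlation function
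$$C(y):=\int v_0(z+y_0)\cdots v_J(z+y_J)\,\mathrm dz.$$
We claim that $C$ has $k$ bounded and uniformly continuous derivatives. We also claim that the bounds and the modulus of continuity are uniform on sets that are bounded in $L^\infty$ and relatively compact in $H^{k/2}$.

Let $S_\nu$ be the Littlewood-Paley cut-off to frequencies $\lesssim2^\nu$. Let $C_\nu$ be the correlation function of $S_\nu v_0,\ldots,S_\nu v_J$. It is smooth with bounded derivatives, and $C_\nu\to C$ uniformly. By telescoping, $C_\nu-C_{\nu-1}$ is a sum of terms with one factor $(S_\nu-S_{\nu-1})v_a$. Such a term vanishes if all other factors are cut off by $S_{\nu-c}$, for a constant $c=c(J)$, because the frequencies must add up to zero. Telescoping again, we may assume that a second factor $v_b$ is localised to frequencies comparable to $2^\nu$.

Estimate these two factors in $L^2$ and the others in $L^\infty$. Let $\epsilon_\nu(v)$ denote the $L^2$-norm of the part of $v$ with frequencies comparable to $2^\nu$. Bernstein's inequality gives, for $\nu>c$,
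$$\|C_\nu-C_{\nu-1}\|_{C^k}\lesssim\sum_{a\neq b}2^{\nu k}\epsilon_\nu(v_a)\epsilon_\nu(v_b)\prod_{l\neq a,b}\|v_l\|_{L^\infty}.$$
By the Cauchy-Schwarz inequality this is summable in $\nu$, with uniformly small tails on compact subsets of $H^{k/2}$. The claim follows.

For (a), write $\delta_yg_l(z)=\int_0^1y\cdot\nabla g_l(z+sy)\,\mathrm ds$, and note that $\nabla g_l\in L^\infty\cap H^{k/2}$. Then $\Lambda$ is a sum of monomials of degree $J$ in $y$, each multiplied by an average of correlation functions composed with linear maps. Apply Taylor's formula of order $k$ to the latter. If $k\geq1$, this gives the expansion in the weighted $C^1$-norm. If $k=0$, it gives the expansion in the weighted supremum norm. In that case $h^{-J}\Lambda(h\,\cdot)$ is also bounded in the weighted Lipschitz norm, since the $g_l$ are Lipschitz. Interpolation then gives convergence in $\cE$.

For (b), we have
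$$\partial_a\partial_b\Lambda(y)=-\int\partial_ag_0(z)\,\partial_bg_1(z+y)\,\mathrm dz.$$
So $\Lambda$ has $k+2$ bounded and uniformly continuous derivatives, and Taylor's formula applies.

For (c), set $Q(y,y'):=\int g_0(z)\big(g_1(z+y)-g_1(z+y')\big)^2\mathrm dz$. Then
$$2\Lambda(y_1,y_2)=Q(y_1,0)+Q(0,y_2)-Q(y_1,y_2).$$
The substitution $z\mapsto z+y+y'$ in $Q(-y,-y')$ gives
$$Q(y,y')-Q(-y,-y')=-\int\delta_{y+y'}g_0(z)\,\big(g_1(z+y)-g_1(z+y')\big)^2\,\mathrm dz.$$
The integrand is a product of three differences, and the argument for (a) applies to it.
\end{proof}

\begin{lemma}\label{lem:normal}
Let $r$ be an integer. By integration by parts, every local density of weight at most $2r+1$ can be changed into one in which all $|\mu_l|\leq r$, without increasing the weight. Such a density $\beta[f]$ is integrable for $f\in\mathrm{Lip}\cap H^r$. If $f_\nu\to f$ in $H^r$ with bounded Lipschitz norms, then $\beta[f_\nu]\to\beta[f]$ in $L^1$.
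\end{lemma}

\begin{proof}
At most one factor of a monomial has order greater than $r$. Move derivatives off that factor, one at a time. This keeps the other orders at most $r$, unless the monomial is $c\,\partial^\mu f\,\partial^{\mu'}f$ with $|\mu|=r+1$ and $|\mu'|=r$.

In that case, move alternately one of the derivatives in $\mu$ to the second factor and one of the derivatives in $\mu'$ to the first. Whenever a derivative falls on $c(x,f)$, we get monomials of the desired form. After $2r+1$ steps the two factors have been exchanged and the sign has changed. So twice the monomial is equivalent to a density of the desired form.

If all $|\mu_l|\leq r$ and the weight is at most $2r+1$, then $\sum_l(|\mu_l|-1)\leq2r-2$. This follows from the first bound when $J\leq2$, and from the second when $J\geq3$. For $2\leq|\mu|\leq r$, set $\theta:=(|\mu|-1)/(r-1)$. The Gagliardo-Nirenberg inequality gives
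$$\|\partial^\mu g\|_{L^{2/\theta}}\lesssim\|g\|_{\rm Lip}^{1-\theta}\|g\|_{H^r}^\theta.$$
Apply this to $f$ and to $f_\nu-f$, and use H\"older's inequality. It follows that the product of the factors of order at least two converges in $L^1$. The remaining factors are uniformly bounded and converge in measure.
\end{proof}

\end{document}
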